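\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\D{\mathbb{D}}
\def\cW{\mathcal{W}}
\def\cC{\mathcal{C}}
\def\fc{\mathfrak{c}}
\def\ff{\mathfrak{f}}
\def\rd{{\rm d}}

\title{Exotic contact balls in the standard contact Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Eliashberg by finding, in the standard contact $\R^{2n+1}$ for every $n\ge 2$, a smooth closed ball with convex boundary whose interior is not contactomorphic to the standard $\R^{2n+1}$. For $n\ge 5$, we find infinitely many such balls with pairwise non-contactomorphic interiors.
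\end{abstract}

\maketitle

\section{Introduction}

Open subsets of a Darboux chart are a basic testing ground for flexibility in contact topology. In dimension $3$, Eliashberg \cite{El93} proved that every open subset of $(\R^3,\xi_{std})$ diffeomorphic to $\R^3$ is contactomorphic to $(\R^3,\xi_{std})$. In all dimensions, the same conclusion holds for domains that are star-shaped with respect to the contact dilation \cite[Remark 2.7]{El18}. This led him to ask two questions for $n>2$ \cite[Problem 2.8]{El18}. Does $(\R^{2n+1},\xi_{std})$ contain a closed ball with convex boundary whose interior is not contactomorphic to $(\R^{2n+1},\xi_{std})$? Does it contain any open subset that is diffeomorphic, but not contactomorphic, to it? Here a hypersurface is \emph{convex} if it is transverse to a contact vector field.

The closest earlier results concern other ambient spaces. Fauteux-Chapleau and Helfer \cite{FH} constructed infinitely many exotic tight contact structures on $\R^{2n+1}$ for $n\ge2$, but their construction does not place them inside the standard one. Uljarevi\'c \cite{Ul} found smooth balls that cannot be squeezed in certain exotic contact spheres. The non-squeezing theorem of Eliashberg, Kim and Polterovich \cite{EKP} takes place in $\R^{2n}\times S^1$. In this note, we answer both questions affirmatively, including the case $n=2$.

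\begin{theorem}\label{thm:main}
For every $n\ge 2$, there is a compact domain $\Omega\subset(\R^{2n+1},\xi_{std})$, diffeomorphic to the closed ball and with convex boundary, whose interior is not contactomorphic to $(\R^{2n+1},\xi_{std})$.
\end{theorem}

By \cite{El93}, the range of dimensions is optimal. In higher dimensions, we can also tell such balls apart from one another.

\begin{theorem}\label{thm:2}
For every $n\ge 5$, there are infinitely many domains as in Theorem \ref{thm:main} whose interiors are pairwise non-contactomorphic.
\end{theorem}

The restriction $n\ge5$ enters only through a construction of Lazarev and Sylvan \cite{LS}, and we do not know how to remove it.

\begin{conjecture}
Theorem \ref{thm:2} holds for every $n\ge2$.
\end{conjecture}

Our balls are thickenings of contractible Weinstein domains $W$. The main step is Proposition \ref{prop:disk}: if the thickening has standard interior, then every closed Lagrangian in $W$ bounds a holomorphic disk. To exclude such disks, we use a Riemann--Hurwitz count that resembles the scheme of Li and Zhou \cite{LZ}, based on Avdek's intersection grading \cite{Av}. One projects to the plane, records the intersection numbers of a curve with the fibers, and obtains linear inequalities with only the trivial solution. In \cite{LZ} this singles out one holomorphic plane. Here it leaves no curve at all. A torus bounding no holomorphic disk in a contractible Stein surface was first found by Seidel and Smith \cite{SS}. Our examples, built from torus knots, exist in all dimensions $2n\ge4$.

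\section{Contactizations}

\subsection{Convex domains from Weinstein domains}
Let $(W,\lambda,\Phi)$ be a connected Weinstein domain of dimension $2n$, normalized so that $0\le\Phi\le1$ and $\partial W=\Phi^{-1}(1)$. We take $\Phi$ to be Morse with distinct critical values. We write $\widehat W$ for the completion, $Z$ for the Liouville vector field, and $Z^t$ for its flow. The core $\fc\subset W$ is the union of the finitely many stable manifolds, each of dimension at most $n$.

The contactization is $\widehat W\times\R$ with the contact form $\alpha=\rd z+\lambda$. We set
$$\Omega(W):=\{(w,z)\in W\times\R\mid \Phi(w)+z^2\le1\},\qquad U(W):=\operatorname{int}\Omega(W).$$
This is the contact surrounding of \cite[\S2]{El18}. Smoothly, it is $W\times[-1,1]$ with rounded corners. The vector field $v=Z+z\partial_z$ is contact, and
$$v(\Phi+z^2)=\rd\Phi(Z)+2z^2>0\quad\text{along }\partial\Omega(W).$$
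Hence $\partial\Omega(W)$ is convex. The flow of $-v$ moves $\Omega(W)$ into any given neighborhood of $\fc\times\{0\}$.

\begin{lemma}\label{lem:ball}
If $W$ is contractible and $n\ge3$, then $\Omega(W)$ is diffeomorphic to the closed ball.
\end{lemma}
\begin{proof}
The manifold $\Omega(W)$ has dimension $2n+1\ge7$ and is built from handles of index at most $n$. So its boundary has the same fundamental group as $\Omega(W)$, which is trivial. The claim follows from the $h$-cobordism theorem.
\end{proof}

\subsection{Embedding into the standard space}
The following is an instance of the $h$-principle for Weinstein hypersurfaces, cf.\ \cite{La}. We include a proof.

\begin{proposition}\label{prop:embed}
If $TW$ is trivial as a complex vector bundle, then $\Omega(W)$ has a contact embedding into $(\R^{2n+1},\xi_{std})$.
\end{proposition}
\begin{proof}
Identify $\ker\alpha$ with the pullback of $TW$, and fix a trivialization $\tau$. We first construct a contact immersion $f$ of a neighborhood of $W\times\{0\}$ into $\R^{2n+1}$ whose derivative on $\ker\alpha$ is homotopic to $\tau$. We use induction on the critical points of $\Phi$.

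Suppose $f$ is defined near $W_j\times\{0\}$, where $W_j$ is a regular sublevel set, and let $W_{j+1}$ contain one more critical point. Let $D\subset W_{j+1}\setminus\operatorname{int}W_j$ be its stable disk, so that $D\times\{0\}$ is isotropic. The derivative of $f$ extends over $D\times\{0\}$ as a bundle map in the class of $\tau$. By the relative $h$-principle for isotropic immersions \cite[\S7.2]{CE}, the map $f$ extends over $D\times\{0\}$ as an isotropic immersion in this formal class. The homotopy of formal data also extends the given isomorphism of conformal symplectic normal bundles from $\partial D$ to $D$. The isotropic neighborhood theorem then extends $f$ to a contact immersion near $(W_j\cup D)\times\{0\}$. The flow of $-v$ moves $W_{j+1}\times\{0\}$ into this neighborhood, and precomposing with it completes the induction.

Next we make $f$ injective on $\fc\times\{0\}$. Since $f$ is locally injective, the set
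$$\Delta=\{(a,b)\in(\fc\times\{0\})^2\mid a\ne b,\ f(a)=f(b)\}$$
is compact. Contact vector fields supported near a point span the tangent space at that point. So there is a family $g_s$, $s\in\R^m$, of compactly supported contactomorphisms of the domain of $f$, with $g_0=\operatorname{id}$, such that
$$s\longmapsto f(g_s(a))-f(g_s(b))\in\R^{2n+1}$$
is a submersion for small $s$ and all $(a,b)$ near $\Delta$. For small $s$, every double point of $f\circ g_s$ on $\fc\times\{0\}$ lies near $\Delta$. Restrict $a$ and $b$ to two stable manifolds. The triples $(s,a,b)$ giving a double point then form a manifold of dimension at most $m+2n-(2n+1)<m$. By Sard's theorem, $f\circ g_s$ is injective on $\fc\times\{0\}$ for almost every small $s$. It therefore embeds a neighborhood of $\fc\times\{0\}$, into which the flow of $-v$ moves $\Omega(W)$.
\end{proof}

\subsection{Source of holomorphic disks}
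We use the following form of Gromov's theorem.

\begin{theorem}[\cite{Gr,Ch}]\label{thm:Gromov}
Let $(M,\omega,J)$ be a geometrically bounded symplectic manifold, and let $L\subset M$ be a closed Lagrangian. If a compactly supported Hamiltonian isotopy displaces $L$ from itself, then there is a non-constant $J$-holomorphic sphere, or a non-constant $J$-holomorphic disk with boundary on $L$.
\end{theorem}

The proof of the next proposition lifts a contact isotopy to the symplectization, in the spirit of \cite{EHS}. The Lagrangian is not assumed to be exact.

\begin{proposition}\label{prop:disk}
Let $T\subset\widehat W$ be a closed Lagrangian, and let $K\subset\widehat W$ be a compact set containing $Z^{-t}(T)$ for all $t\ge0$. Suppose $K\times\{0\}$ lies in an open subset $U\subset\widehat W\times\R$ that is contactomorphic to $(\R^{2n+1},\xi_{std})$. Then for every compatible almost complex structure $J$ on $\widehat W$ that is cylindrical at infinity, $T$ bounds a non-constant $J$-holomorphic disk.
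\end{proposition}
\begin{proof}
Since $K$ is not open, $U$ contains a point outside $K\times\R$. The contact dilation of $U\cong\R^{2n+1}$ centered at this point shrinks $K\times\{0\}$ into an arbitrarily small neighborhood of it. Cutting off the contact Hamiltonian, we get the time-one map $\chi$ of a compactly supported contact isotopy of $\widehat W\times\R$ with
$$\chi(K\times\{0\})\cap(K\times\R)=\emptyset.$$
Choose $\ell$ so that this isotopy is supported in $\{|z|<\ell/4\}$, and put $S^1=\R/\ell\Z$. On $\widehat W\times S^1$, run the inverse isotopy together with its translate by $\ell/2$. Their supports are disjoint, and the resulting contactomorphism $\psi$ satisfies
\begin{equation}\label{eqn:avoid}
\psi(K\times S^1)\cap\big(K\times\{0,\ell/2\}\big)=\emptyset.
\end{equation}
Write $\psi^*\alpha=g\alpha$, and fix $C\ge1$ with $C^{-1}\le g\le C$.

Consider $M=\widehat W\times T^*S^1$ with the Liouville form $\lambda+r\,\rd z$, where $r$ is the fiber coordinate. Define
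$$\pi\colon\{r>0\}\to\widehat W\times S^1,\qquad \pi(w,r,z)=(Z^{-\log r}(w),z).$$
Since $(Z^t)^*\lambda=e^t\lambda$ and $\lambda(Z)=0$, we have $r\,\pi^*\alpha=\lambda+r\,\rd z$. Thus $(\pi,r)$ identifies $\{r>0\}$ with the symplectization of $\widehat W\times S^1$.

Fix $\rho>C$ and let $L=T\times\{r=\rho\}$, so that $\pi(L)\subset K\times S^1$. The contact isotopy ending at $\psi$ lifts to a Hamiltonian isotopy of $\{r>0\}$, whose time-one map divides $r$ by $g\circ\pi$. After a cutoff, it gives a compactly supported Hamiltonian isotopy of $M$ carrying $L$ to a Lagrangian $L_1$ with
\begin{equation}\label{eqn:L1}
L_1\subset\{1\le r\le C\rho\},\qquad \pi(L_1)\subset\psi(K\times S^1).
\end{equation}

Next, choose an embedded non-contractible circle $\delta\subset T^*S^1$ that meets the band $\{1\le r\le C\rho\}$ exactly in the two vertical segments over $z=0$ and $z=\ell/2$. These segments are joined by one arc above the band and one below it. We choose the arcs so that $\int_\delta r\,\rd z=\rho\ell$. Then $\delta$ is Hamiltonian isotopic to $\{r=\rho\}$, so $L_2=T\times\delta$ is Hamiltonian isotopic to $L$. Since $Z^{-\log r}(T)\subset K$ for $r\ge1$, we have
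$$\pi\big(L_2\cap\{1\le r\le C\rho\}\big)\subset K\times\{0,\ell/2\}.$$
By \eqref{eqn:avoid} and \eqref{eqn:L1}, the Lagrangians $L_1$ and $L_2$ are disjoint. Hence $L$ is displaceable.

Apply Theorem \ref{thm:Gromov} to the product of $J$ with the standard complex structure on $T^*S^1$. As $M$ is exact, we obtain a non-constant disk with boundary on $L$. Its component in $T^*S^1$ has zero area, because $\pi_2(T^*S^1,\{r=\rho\})=0$. So its component in $\widehat W$ is non-constant.
\end{proof}

\section{Torus knots}

Fix coprime integers $2\le p<q$ and an integer $n\ge2$. Let $\Sigma=\{x^p-y^q=1\}\subset\C^2$. The group $G$ of $pq$-th roots of unity acts freely on $(\C^*)^{n-1}\times\Sigma$ by
$$\zeta\cdot(s_1,s_2,\ldots,s_{n-1},x,y)=(\zeta s_1,s_2,\ldots,s_{n-1},\zeta^{-q}x,\zeta^{-p}y).$$
The map to $(s_1^qx,s_1^py,s_2,\ldots,s_{n-1})$ identifies the quotient with the open subset
$$\big(\C^2\setminus\{x^p=y^q\}\big)\times(\C^*)^{n-2}\subset\C^n.$$
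The function
$$\varphi=\sum_{i=1}^{n-1}(\log|s_i|)^2+|x|^2+|y|^2$$
is $G$-invariant, exhausting and strictly plurisubharmonic, and its critical set is compact. We use the Liouville form $\lambda=-\rd\varphi\circ J$ on the quotient, where $J$ is the complex structure.

Choose $R>1$ so large that the curve $\gamma=\Sigma\cap\{|y|=R\}$ contains no critical point of $|x|^2+|y|^2$ on $\Sigma$. The product $(S^1)^{n-1}\times\gamma$ is a $G$-invariant Lagrangian, and we denote its quotient by $T$. Let $V=\{\varphi\le c\}$ be a sublevel set in the quotient that contains $T$ and all critical points in its interior. After a small perturbation of $\varphi$ near its critical set, away from $T$, the domain $V$ is Weinstein.

Let $E$ be the exterior of the $(p,q)$ torus knot. Weighted scaling identifies $(S^1\times\Sigma)/G=\{|x^p-y^q|=1\}$ with the complement of this knot in $S^3$. Hence, up to rounding corners,
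\begin{equation}\label{eqn:V}
V\cong E\times (S^1)^{n-2}\times D^{n-1}.
\end{equation}
In particular, $V$ has the homology of $(S^1)^{n-1}$.

\begin{claim}\label{claim}
Every holomorphic disk in $V$ with boundary on $T$ is constant.
\end{claim}
\begin{proof}
Lift the disk to $u\colon\D\to(\C^*)^{n-1}\times\Sigma$. Each $\log|s_i\circ u|$ is harmonic and vanishes on $\partial\D$, so each $s_i\circ u$ is constant. Put $X=x\circ u$ and $Y=y\circ u$.

The projection $y$ sends $\gamma$ to the circle $\{|y|=R\}$, which bounds one bounded region of the plane. Let $N$ be the intersection number of $u$ with a fiber over this region, that is, the winding number of $Y|_{\partial\D}$. By positivity of intersection, $N\ge0$. If $N=0$, then $Y$ omits the region and $|Y|\le R$ by the maximum principle. So $Y$ is constant, and hence so is $u$.

Suppose $N>0$. Then $Y$ is a proper map of degree $N$ between open disks, so $Y'$ has exactly $N-1$ zeros there, counted with multiplicity. Let $\eta$ be one of the $q$ roots of $\eta^q=-1$. Since $X^p=Y^q+1$, every zero of $Y-\eta$ has order divisible by $p$. In other words, the intersection number of $u$ with the reduced fiber over $\eta$ is $N/p$. So $Y^{-1}(\eta)$ has at most $N/p$ points, and it carries at least $N-N/p$ zeros of $Y'$. Summing over $\eta$, we get
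$$q\Big(1-\frac1p\Big)N\le N-1.$$
This has no positive solution, because $q(1-1/p)\ge3/2$.
\end{proof}

\begin{lemma}\label{lem:W}
There is a contractible Weinstein domain $W$, obtained from $V$ by attaching Weinstein handles, such that $\Omega(W)$ is diffeomorphic to the closed ball.
\end{lemma}
\begin{proof}
First let $n=2$. Since $\pi_1(\partial V)\to\pi_1(V)$ is onto, there is a Legendrian knot in $\partial V$ that is homotopic in $V$ to a meridian $\mu\subset\partial E$. Attach a Weinstein $2$-handle along it. The meridian normally generates $\pi_1(E)$ and generates $H_1(E)=\Z$, and $H_2(E)=0$. So the resulting domain $W$ is contractible.

By \eqref{eqn:V}, $\Omega(W)$ is obtained from $E\times D^2$ by attaching one $2$-handle. The map $\pi_1(\partial(E\times D^2))\to\pi_1(E\times D^2)$ is an isomorphism, and homotopic circles in a $4$-manifold are isotopic. So we may take the attaching circle to be $\mu\times\{0\}$. Choose a map $\vartheta\colon E\to S^1$ of degree one on $\mu$. The diffeomorphism $(e,\xi)\mapsto(e,\vartheta(e)\xi)$ of $E\times D^2$ fixes this circle and interchanges its two framings. We may therefore use the product framing. Attaching a $3$-dimensional $2$-handle to $E$ along $\mu$ gives $D^3$, so $\Omega(W)\cong D^3\times D^2$.

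Now let $n\ge3$. As a domain in $\C^n$, $V$ has a trivialization of its complex tangent bundle. Let $V'$ be a parallelized $2n$-manifold built from handles of index at most $n$, and let $k\le n-1$. Every element of $\pi_k(V')$ is represented by an embedded sphere in $\partial V'$. This sphere has a framing for which the parallelization extends over the attached handle \cite[\S\S5--6]{KM}.

In this way, we attach smooth handles of index at most $n-1$ to $V$ and obtain an $(n-2)$-connected manifold $V'$. Since $H_n(V)=0$ and $H_{n-1}(V)=\Z$, we have $H_n(V')=0$, and $H_{n-1}(V')$ is free. By the Hurewicz theorem, we can attach $n$-handles along a basis of $H_{n-1}(V')$. The result $W$ is contractible, and its parallelization extends the almost complex structure of $V$.

By Eliashberg's existence theorem \cite[Theorem 13.1]{CE}, an almost complex cobordism of dimension $2n\ge6$ with handles of index at most $n$ carries a Weinstein structure extending a given one near its negative boundary. We apply this to $W\setminus\operatorname{int}V$. Then Lemma \ref{lem:ball} finishes the proof.
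\end{proof}

We extend the complex structure of $V$ to a compatible almost complex structure $J$ on $\widehat W$ that is cylindrical at infinity. The next lemma is the usual integrated maximum principle, cf.\ \cite[Lemma 7.2]{AS}.

\begin{lemma}\label{lem:escape}
Every $J$-holomorphic disk in $\widehat W$ with boundary on $T$ is contained in $V$.
\end{lemma}
\begin{proof}
Let $u$ be such a disk. Choose a regular value $c'<c$ of $\varphi$, close to $c$, such that $u$ is transverse to $\{\varphi=c'\}$ and $T\subset\{\varphi<c'\}$. Let $S\subset\operatorname{int}\D$ be the preimage of the complement of $\{\varphi<c'\}$ in $\widehat W$. If $S$ is non-empty, then so is $\partial S$. For a positive tangent vector $\tau$ to $\partial S$, the vector $j\tau$ points into $S$, and so
$$u^*\lambda(\tau)=-\rd(\varphi\circ u)(j\tau)<0.$$
By Stokes' theorem, $u|_S$ has negative area, which is impossible.
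\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $W$ be given by Lemma \ref{lem:W}, so that $\Omega(W)$ is a ball with convex boundary. Since $W$ is contractible, Proposition \ref{prop:embed} embeds $\Omega(W)$ into $(\R^{2n+1},\xi_{std})$.

The compact set $K=V$ contains $Z^{-t}(T)$ for all $t\ge0$, and $K\times\{0\}\subset U(W)$. If $U(W)$ were contactomorphic to $(\R^{2n+1},\xi_{std})$, then Proposition \ref{prop:disk} would give a non-constant $J$-holomorphic disk with boundary on $T$. By Lemma \ref{lem:escape} this disk lies in $V$, contradicting Claim \ref{claim}.
\end{proof}

\section{Some other Weinstein balls}

In this section, we distinguish the manifolds $U(W)$ using wrapped Fukaya categories. These are $\Z/2$-graded, with coefficients in a field $\F$ and trivial background class. All Weinstein structures are taken to be generic, so that the cocores of the critical handles are properly embedded. For a Liouville manifold $X$ and a closed subset $\ff\subset\partial_\infty X$, we write $\cW(X,\ff)$ for the partially wrapped category.

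We need the following results of Ganatra, Pardon and Shende \cite{GPS}. In (1) and (2), $\fc'$ is the core of a Weinstein hypersurface $W'\subset\partial_\infty X\setminus\ff$, and $\Omega'\subset\partial_\infty X\setminus\ff$ is a contact surrounding of $W'$.
\begin{enumerate}
\item Inclusions of stops $\ff_0\subset\ff_1$ induce functors $\cW(X,\ff_1)\to\cW(X,\ff_0)$, compatibly with composition. The functor $\cW(X,\ff\cup\Omega')\to\cW(X,\ff\cup\fc')$ is a quasi-equivalence.
\item The category $\cW(X,\ff)$ is the quotient of $\cW(X,\ff\cup\fc')$ by the linking disks of $\fc'$. These are the images of the cocores of $W'$ under a functor $\cW(W')\to\cW(X,\ff\cup\fc')$.
\item For a Weinstein domain $W$, regard $\widehat W\times\R/2\pi\Z$ as the complement of the binding in $\partial_\infty(\widehat W\times\C)$. By the K\"unneth theorem, $\cW(\widehat W\times\C,\fc\times\{\pi\})=0$, and $\cW(W)$ embeds fully faithfully into $\cW(\widehat W\times\C,\fc\times\{0,\pi\})$.
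\item The category $\cW(W)$ is generated by the cocores. If $W$ is obtained from $V$ by attaching Weinstein handles, then $\cW(V)$ is a quotient of $\cW(W)$, after passing to twisted complexes.
\end{enumerate}

\begin{proposition}\label{prop:invariance}
Let $W$ and $W'$ be contractible Weinstein domains such that $U(W)$ and $U(W')$ are contactomorphic. If $\cW(W';\F)=0$, then $\cW(W;\F)=0$.
\end{proposition}
\begin{proof}
Let $\psi\colon U(W')\to U(W)$ be a contactomorphism. Replacing $(\lambda',z)$ by $(-\lambda',-z)$ reverses the coorientation of $U(W')$ and replaces $\cW(W')$ by its opposite category. So we may assume that $\psi$ preserves coorientations.

Put $X=\widehat W\times\C$. As in (3), we view $U(W)$ as an open subset of $\partial_\infty X$ disjoint from $\fc\times\{\pi\}$. For a compact set $A\subset U(W)$, define
$$\cC(A):=\cW\big(X,(\fc\times\{\pi\})\cup A\big).$$
For $t<1$ close to $1$, the sets $\Omega_t=\{\Phi+z^2\le t\}$ are contact surroundings with core $\fc\times\{0\}$, and they exhaust $U(W)$. Define $\Omega'_t\subset U(W')$ in the same way. We can choose $t$ and then $t'$ so that
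$$\fc\times\{0\}\subset\psi(\Omega'_t)\subset\Omega_{t'}.$$
By (1), the composition
\begin{equation}\label{eqn:retract}
\cC(\Omega_{t'})\longrightarrow\cC(\psi(\Omega'_t))\longrightarrow\cC(\fc\times\{0\})
\end{equation}
is a quasi-equivalence.

The set $\psi(\Omega_t')$ is a contact surrounding with core $\psi(\fc'\times\{0\})$. Since $\cW(W')=0$, the linking disks of this core are zero objects by (2). Hence (1), (2) and (3) give
$$\cC(\psi(\Omega'_t))\simeq\cC(\psi(\fc'\times\{0\}))\simeq\cC(\emptyset)=0.$$
Then \eqref{eqn:retract} shows that $\cC(\fc\times\{0\})=0$, and (3) gives $\cW(W)=0$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
The domain $W$ of Lemma \ref{lem:W} has $\cW(W;\F)\ne0$ for every field $\F$.
\end{lemma}
\begin{proof}
Suppose $\cW(W)=0$. By (4), every cocore $D$ of $V$ has $HW^*(D,D)=0$. Let $\widetilde V\subset(\C^*)^{n-1}\times\Sigma$ be the $pq$-fold cover of $V$. Its cocores are the lifts $\widetilde D$ of the cocores of $V$, and $HW^*(\widetilde D,\widetilde D)$ is a direct summand of $HW^*(D,D)$. Hence $\cW(\widetilde V)=0$ by (4).

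On the other hand, the completion of $\widetilde V$ is Liouville isomorphic to the product of $(T^*S^1)^{n-1}$ with a Liouville surface of genus $(p-1)(q-1)/2\ge1$. Such a surface contains an exact non-separating simple closed curve. So the product contains an exact Lagrangian torus, which is a non-zero object. This is a contradiction.
\end{proof}

\begin{theorem}[\cite{LS}]\label{thm:LS}
Let $W$ be a Weinstein domain of dimension $2n\ge10$, and let $P$ be a finite set of primes. There is a Weinstein subdomain $W_P\subset W$, diffeomorphic to $W$, such that $\cW(W_P;\F_l)=0$ for $l\in P$, while for primes $l\notin P$ the categories of twisted complexes over $\cW(W_P;\F_l)$ and $\cW(W;\F_l)$ are equivalent.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Apply Theorem \ref{thm:LS} to the domain $W$ of Lemma \ref{lem:W}. Each $W_P$ is contractible. By Lemma \ref{lem:ball} and Proposition \ref{prop:embed}, $\Omega(W_P)$ is a ball with convex boundary that embeds into $(\R^{2n+1},\xi_{std})$.

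By Lemma \ref{lem:nonzero}, $\cW(W_P;\F_l)=0$ exactly when $l\in P$. Proposition \ref{prop:invariance} then shows that the contactomorphism type of $U(W_P)$ determines $P$. At most one of these infinitely many pairwise distinct interiors is standard, and we discard it.
\end{proof}

\end{document}
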